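\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\cost}{\textnormal{cost}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\down}{\textnormal{down}}
\newcommand{\OPT}{\textnormal{OPT}}
\newcommand{\ALG}{\textnormal{ALG}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathcal{R}}

\title{The Exact Competitive Ratio of Chasing Small Sets\\ Against Adaptive Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the deterministic competitive ratio of chasing sets of at most $k$ points in a metric space, or equivalently of traversing layered graphs of width $k$. For every $k$ it equals $D_k$, where $D_1=1$ and $D_{k+1}=2D_k+\sqrt{8+8D_k}+3$. This proves a conjecture of Coester and Tudose, who established the lower bound, matched it for $k=3$, and came within a factor of $60$ in general. Our algorithm does not need to know $k$, and its guarantee has no additive term.

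We also show that $D_k$ is a lower bound for randomized algorithms against adaptive online adversaries, improving on $2^{k-1}$. Hence randomization is of no help against adaptive adversaries. This lower bound carries over to the $k$-taxi problem.
\end{abstract}

\section{Introduction}

\paragraph{Problem definition.} In small set chasing, or metrical service systems~\cite{CL91}, a player starts at a point $y_0$ of a metric space and receives nonempty sets $Y_1,Y_2,\dots$ of at most $k$ points each. On receiving $Y_t$, it must pick $y_t\in Y_t$ and pay $\dist(y_{t-1},y_t)$. It knows neither the future requests nor $k$. An algorithm is $\rho$-competitive if it never pays more than $\rho$ times the cost of the best solution in hindsight.

In layered graph traversal~\cite{PY91}, a searcher walks from a source to a target in a graph with nonnegative edge lengths. The vertices are arranged in layers of size at most $k$, the \emph{width}, and every edge joins two consecutive layers. The source and the target form the first and the last layer. Each layer, with its edges to the preceding one, becomes visible once the searcher reaches the preceding layer. The distance walked is compared with the distance from source to target. The two problems are equivalent~\cite{FFK98}.

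\paragraph{Related work on deterministic algorithms.} For $k=2$ the optimal ratio is $9$~\cite{CL91,PY91}. For general $k$, Fiat et al.~\cite{FFK98} placed it between $2^{k-2}$ and $O(9^k)$. The upper bound was lowered to $O(k^32^k)$ by Ramesh~\cite{Ram95} and to $O(k2^k)$ by Burley~\cite{Bur96}. Recently, Coester and Tudose~\cite{CT26} showed that the ratio is $\Theta(2^k)$. More precisely, they proved that it lies between $D_k$ and $60D_k$, where
\begin{equation}\label{eq:Dk}
D_1=1\qquad\text{and}\qquad D_{k+1}=2D_k+\sqrt{8+8D_k}+3.
\end{equation}
They conjectured that the lower bound is the truth, verified this for $k=3$, and exhibited an obstacle to extending their potential function to $k=4$. To our knowledge, the conjecture was open for every $k\ge4$.

\paragraph{Context and motivation.} The case $k=2$ contains the problem of searching for a point on a line, where the ratio $9$ is attained by doubling~\cite{BN70,BCR93}. The conjecture thus asks for the exact counterpart of this classical result when the searcher faces $k$ options that may split and disappear. Bounds for the problem also transfer to other settings. Algorithms for it are used to combine predictors~\cite{ACE23} and to explore trees with a team of agents~\cite{CM25}, and lower bounds for it apply to the $k$-taxi problem~\cite{CK19}.

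\paragraph{Randomized algorithms and different adversarial models.} If the requests are fixed in advance by an oblivious adversary, the randomized competitive ratio is $\Theta(k^2)$~\cite{BCR22,BCR23}. An \emph{adaptive} adversary instead chooses each request after seeing the earlier answers. If it may serve the requests in hindsight, then randomization is useless for general reasons~\cite{BBK94}. An \emph{adaptive online} adversary must serve each request when issuing it, and the expected costs of the two players are compared. In this model the general theory leaves room for a quadratic gain from randomization~\cite{BBK94}. The best lower bound for small set chasing was $2^{k-1}$~\cite{CT26}.

\subsection{Our results}

Our main theorem confirms the conjecture.

\begin{theorem}\label{th:upper}
There is a deterministic online algorithm that, for every $k\ge1$ and without knowing $k$, is $D_k$-competitive for chasing sets of cardinality at most $k$. The same holds for layered graph traversal of width $k$.
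\end{theorem}

The sequence begins $1,\ 9,\ 29.94\ldots,\ 78.62\ldots,\ 185.48\ldots$, and numerically $D_k\approx 8.1\cdot2^k$ for large $k$. In Appendix~\ref{app:LB} we show that the algorithm remains exactly optimal when randomization is allowed.

\begin{theorem}\label{th:lower}
There is a metric space in which, for every $k\ge 1$, no randomized algorithm for chasing sets of cardinality at most $k$ has competitive ratio below $D_k$ against adaptive online adversaries. This holds even if the algorithm knows $k$ and an additive constant is allowed.
\end{theorem}

So the competitive ratio is $D_k$ for deterministic algorithms, and also for randomized algorithms against either kind of adaptive adversary. In Appendix~\ref{app:taxi} we deduce the following.

\begin{corollary}\label{cor:taxi}
On general metric spaces, no randomized algorithm for the (hard) $k$-taxi problem has competitive ratio below $D_k$ against adaptive online adversaries.
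\end{corollary}

The previous bound for general $k$ in this model was $2^k-1$~\cite{CK19}. The case $k=2$ of the corollary is due to Coester, Huang and Poon~\cite{CHP26}, who also give an upper bound of $9^{k-1}$.

\subsection{Overview of techniques}

We use the switching rule of~\cite{CT26}. The algorithm moves in a binary tree, and it abandons one side of a branching vertex when the shortest path into that side exceeds the shortest path into the other by a certain factor. In~\cite{CT26} the factor is determined by the number of branching vertices \emph{above} the vertex, and edge lengths are distorted whenever this number drops. The distortion is the source of the factor $60$. We instead determine the factor from the largest number of leaves that have ever coexisted \emph{below} the vertex, and we distort nothing.

Most of the work is in the analysis. It counts only movement away from the root, which turns~\eqref{eq:Dk} into the recurrence $s_{k+1}^2=s_k^2+(s_k+1)^2$ for $s_k=\sqrt{(D_k+1)/2}$. Roughly, we show that a subtree which has had at most $p$ leaves so far, and will have at most $q$ leaves from now on, costs at most $s_ps_q$ per unit of progress. The basic inductive step for this bound is the Cauchy--Schwarz inequality. The difficulty is that a subtree may acquire more leaves once its sibling has died. We therefore let $q$ vary over time and add a surcharge whenever it rises. The surcharge is due only for branching vertices that outlive the sibling. These vertices limited the sibling's own number of leaves, and the resulting saving pays the surcharge.

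The lower bound uses the recursive construction with two branches from~\cite{FFK98,CT26}. As noted in~\cite{CT26}, an online adversary has to commit to a branch before it knows when the instance should stop. We select the stopping point from the \emph{expected} branch lengths, which are known at the outset.

\subsection{Evolving tree game}\label{sec:game}

We work with the evolving tree game of~\cite{BCR22}, in the form given in~\cite{CT26}. It is played on a rooted tree with nonnegative edge lengths, in which the root has one child and every other inner vertex has two. At the start, the tree is a single edge of length $0$. The adversary has three operations.
\begin{itemize}
\item \textbf{Growth:} lengthen the edge above a leaf.
\item \textbf{Fork:} give a leaf two children, attached by edges of length $0$.
\item \textbf{Deletion:} remove a leaf, other than the only one, along with its edge. The two remaining edges at its parent are merged and their lengths added.
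\end{itemize}
After each operation the algorithm must walk to a leaf, paying the distance. Growth does not carry the algorithm along: to stay at a growing leaf, it has to walk the added length. The game has \emph{width} $k$ if there are never more than $k$ leaves at once. Throughout this paper, the \emph{depth} of a point is its weighted distance from the root. We write $\OPT$ for the least depth of a leaf when the game ends.

The following reduction is known~\cite{FFK98,BCR22,CT26}. We recall the argument in Appendix~\ref{app:reduction}.

\begin{lemma}\label{lem:reduction}
Suppose a deterministic algorithm pays at most $\rho\cdot\OPT$ in every evolving tree game of width $k$. Then it yields $\rho$-competitive deterministic algorithms for chasing sets of cardinality at most $k$ and for layered graph traversal of width $k$. The transformation does not depend on $k$.
\end{lemma}

\section{Lower bound sketch}

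This section is informal; Theorem~\ref{th:lower} is proved in Appendix~\ref{app:LB}. Suppose that with width $k-1$ an adversary can force expected downward movement $R$ per unit of its own cost.

\paragraph{Constructing the instance.} We keep two branches below the root, numbered $0$ and $1$. In super-phase $i$, we extend branch $i\bmod 2$ by tiny instances of width $k-1$ until the algorithm visits the other branch. Let $X_i$ be the random length that the branch has reached by then. For a fixed index $\tau$, the adversary can live in branch $\tau\bmod2$, stop after super-phase $\tau+1$, and pay $X_\tau$.

\paragraph{Online cost analysis.} Let $\mu_i=\E[X_i]$. The expected downward movement is at least about $R(\mu_\tau+\mu_{\tau+1})$ inside the tiny instances, plus $\sum_{i\le\tau}\mu_i$ for changing branches. If this is at most $\rho\mu_\tau$ for all $\tau$, then the numbers $\mu_i$ satisfy the same linear inequalities as the turning points of a deterministic algorithm. These force $\rho\ge R+(\sqrt R+1)^2$, which is~\eqref{eq:Dk} expressed in terms of downward movement.

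\section{Notation}\label{sec:notation}

\paragraph{Constants.} Let $f(\sigma)=\sqrt{\sigma^2+(\sigma+1)^2}$ and $s_j=\sqrt{(D_j+1)/2}$. Then~\eqref{eq:Dk} reads
\[
s_1=1,\qquad s_{j+1}=f(s_j).
\]
For $j\ge2$ let $\Delta_j=s_j-s_{j-1}$ and $x_j=1+1/s_{j-1}\in(1,2]$. The $x_j$ are the switching factors of~\cite{CT26}. For integers $j\ge1$ and $n\ge0$ define
\[
g_j(n)=\begin{cases}
0&\text{if $n=0$ or $j=1$,}\\
\Delta_j&\text{if $n=1$ and $j\ge2$,}\\
\frac85\Delta_j&\text{if $n\ge2$ and $j\ge2$.}
\end{cases}
\]

\begin{lemma}\label{lem:numbers}
The quantity $g_j(n)$ is nondecreasing in $j$ and in $n$. For all real $\sigma\ge1$ and integers $n\ge0$,
\begin{align}
(2\sigma+1)s_{j-1}+\sigma+1&\le f(\sigma)\,s_j&&\text{for }j\ge2,\label{eq:CS}\\
g_j(n)&\le s_j-s_{j-n}&&\text{for }j>n,\label{eq:saving}\\
g_j(n)&\le\tfrac65\Delta_{j+1}&&\text{for }j\ge1,\label{eq:gmax}\\
\sigma g_{j-1}(n)+\left(\sigma+\tfrac65\right)\Delta_j&\le f(\sigma)\,g_j(n+1)&&\text{for }j\ge2.\label{eq:gstep}
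\end{align}
\end{lemma}
\begin{proof}
The left side of~\eqref{eq:CS} is the inner product of $(\sigma,\sigma+1)$ and $(s_{j-1},s_{j-1}+1)$, so~\eqref{eq:CS} is the Cauchy--Schwarz inequality.

Since $f'(\sigma)^2=2-1/f(\sigma)^2$, we have $\frac43\le f'\le\frac32$ on $[1,\infty)$. Hence $\frac43\Delta_j\le\Delta_{j+1}\le\frac32\Delta_j$ for $j\ge2$. This gives monotonicity and~\eqref{eq:gmax}. Inequality~\eqref{eq:saving} is clear for $n\le1$, and for $n\ge2$ we have $s_j-s_{j-n}\ge\Delta_j+\Delta_{j-1}\ge\frac53\Delta_j$.

For $n=0$, inequality~\eqref{eq:gstep} holds because $f(\sigma)-\sigma\ge\sqrt5-1>\frac65$. For $n\ge1$, by~\eqref{eq:gmax} and Cauchy--Schwarz, its left side is at most
\[
\left(\sigma+\tfrac65(\sigma+1)\right)\Delta_j\le\tfrac{\sqrt{61}}5f(\sigma)\Delta_j\le\tfrac85f(\sigma)\Delta_j.\qedhere
\]
\end{proof}

\paragraph{Branches and forks.} Time $t$ refers to the state after the $t$-th operation and the algorithm's response. It is convenient to keep every edge that was ever created and never to merge edges. In the resulting tree, a \emph{branch} $S$ consists of an edge, called its \emph{stem}, and everything below that edge. We write $o_S$ for the depth of the upper end of the stem. If the lower end $v$ of the stem is forked at some time, we call $v$ the \emph{top fork} of $S$. The two branches starting at $v$ are the \emph{children} of $S$, and also the \emph{sides} of $v$. The \emph{forks of $S$} are all the forked vertices below the upper end of its stem. The depth of a fork never changes.

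A branch is \emph{alive} at time $t$ if it contains a leaf of the current tree. The times at which it is alive form an interval. A fork is \emph{present} if both its sides are alive. Thus the present forks are the branching vertices of the current tree. For a branch $S$ alive at time $t$, let
\begin{align*}
m_S(t)&=\text{the least depth of a leaf in $S$ at time $t$},\\
p_S(t)&=\text{the largest number of leaves in $S$ at any one time $t'\le t$}.
\end{align*}
Both are nondecreasing in $t$. We call $p_S(t)$ the \emph{rank} of $S$ and of its top fork.

\section{An induction that almost works}

This section motivates the later definitions and is not used in the proofs.

Consider a fork at depth $0$ in a game of width $k$, with sides $A$ and $B$, and put $\sigma=s_{k-1}$. While both sides are alive, each has at most $k-1$ leaves. We may therefore hope that each causes downward movement at most $\sigma^2$ per unit of depth. Suppose the algorithm switches sides at ratio $x_k=1+1/\sigma$. When the shallower side has depth $r$, the other has been explored to depth at most $r+r/\sigma$; we call the excess its \emph{lead}. The switches cost at most $r(1+x_k^{-1}+x_k^{-2}+\cdots)=(\sigma+1)r$. The total is
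\[
2\sigma^2r+\sigma^2\cdot\frac r\sigma+(\sigma+1)r=s_k^2\,r,
\]
which corresponds to competitive ratio $2s_k^2-1=D_k$.

The trouble begins when $B$ dies and a fork $u$ of $A$ survives. From then on $A$ may have $k$ leaves, so building a lead at $u$ becomes more expensive. The permitted lead is proportional to the depth already explored below $u$, and the budget for that depth has been spent. On the other hand, $B$ had at most $k-2$ leaves ever since $u$ appeared, so we have overcharged $B$.

To use this, we need a bound for a branch whose switching factor is tuned to $p$ leaves but which is limited to $q$ leaves. If both sides cost $s_{p-1}s_{q-1}$ per unit of depth, the calculation above gives the rate $(2s_{p-1}+1)s_{q-1}+s_{p-1}+1$. By~\eqref{eq:CS}, this is at most $s_ps_q$. The next section proves a version of this bound in which both parameters change over time.

\section{The optimal algorithm}

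\subsection{Algorithm description}

We call our algorithm $\ALG$. It maintains the following condition.

\paragraph{Ratio invariant.} Let $v$ be a present fork above $\ALG$'s leaf, with depth $d$ and current rank $p$. If $X$ is the side of $v$ containing $\ALG$ and $Y$ is the other side, then
\[
m_X-d\le x_p\,(m_Y-d).
\]

\paragraph{Growth and fork.} $\ALG$ updates the ranks and considers its previous leaf, or either child if that leaf was just forked. If the invariant holds for this leaf, $\ALG$ occupies it. Otherwise, let $v$ be the highest fork at which the invariant fails. Then $\ALG$ walks to a leaf of least depth below $v$, which lies on the other side of $v$. We call this a \emph{switch at $v$}. It restores the invariant: nothing changes for the forks above $v$, and at the remaining forks on its path $\ALG$ is on a side of least depth.

\paragraph{Deletion.} As in~\cite{CT26}, $\ALG$ first simulates a growth of the leaf to be deleted. It makes this leaf more than twice as deep as every other leaf, and responds as above. Since $x_p\le2$, it ends at a different leaf, and it never walks along the added length. The deletion itself then changes neither a rank nor the value $m_X$ of a surviving branch, so $\ALG$ stays where it is.

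\medskip
In the analysis, we count simulated growths as operations of the game. We also assume that the game ends, at time $T$, with a single leaf. This can be arranged by deleting all leaves but a shallowest one, which preserves $\OPT$ and does not reduce the cost.

$\ALG$ moves downward in two ways: it follows a growing leaf along a stem, or it descends from a fork during a switch at that fork. Let $\down(S)$ be the total length of these movements over all stems and forks of the branch $S$. Let $S_0$ be the branch whose stem is the initial edge. Since $\ALG$ starts at depth $0$ and ends at depth $\OPT$,
\begin{equation}\label{eq:updown}
\cost(\ALG)=2\,\down(S_0)-\OPT.
\end{equation}

\subsection{Clocks and prices}

A branch may grow while $\ALG$ is elsewhere. In the spirit of the forgetting technique of~\cite{CT26}, we ignore such growth until it matters.

\paragraph{Clocks.} The \emph{clock} $c_S(t)$ of a branch $S$ equals $o_S$ before $S$ is created, and keeps its last value once $S$ has died. While $S$ is alive,
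\[
c_S(t)=\begin{cases}
m_S(t)&\text{if $\ALG$ is in $S$ at time $t$,}\\
\max\{c_S(t-1),\,c_{S'}(t)\}&\text{otherwise, where $S'$ is the parent of $S$.}
\end{cases}
\]
The first case always applies to $S_0$. By induction over time and from the root downward, clocks are nondecreasing, and every alive branch $S$ satisfies
\begin{equation}\label{eq:clock}
c_S(t)\le m_S(t),\qquad\text{and}\qquad c_{S'}(t)\le c_S(t)\quad\text{if $S$ has a parent $S'$.}
\end{equation}
The top fork of $S$ is \emph{open} at time $t$ if it is present and its depth is less than $c_S(t)$. For $z\in(o_S,c_S(T)]$ define
\begin{align*}
t_S(z)&=\min\{t: c_S(t)\ge z\},\\
\omega_S(z)&=s_p,\quad\text{where }p=p_S(t_S(z)),\\
n_S(z,t)&=\text{the number of forks of $S$ of depth less than $z$ that are present at time $t$}.
\end{align*}

\begin{claim}\label{cl:open}
If $t\ge t_S(z)$, then every fork counted by $n_S(z,t)$ is open at all times in $[t_S(z),t]$. In particular, $n_S(z,t)$ is nonincreasing for $t\ge t_S(z)$.
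\end{claim}
\begin{proof}
At time $t_S(z)$ all leaves of $S$ have depth at least $z$, so a fork of smaller depth already exists. If it is present at time $t$, it is present in between. It is open because, by~\eqref{eq:clock}, all alive branches inside $S$ have clock at least $z$ at these times.
\end{proof}

\paragraph{Caps and prices.} A \emph{cap} for $S$ is a function $Q\colon\{0,\dots,T\}\to\{1,2,\dots\}$ such that $S$ has fewer than $Q(t)$ open forks at each time $t$. Caps occur only in the analysis and may depend on the entire game. The set of \emph{raises} of $Q$ is
\[
\RR_Q=\{(t,j): 1\le t\le T,\ Q(t-1)\le j<Q(t)\}.
\]
So $(t,j)$ records that the cap passes from $j$ to $j+1$ at time $t$. The \emph{price} of a depth $z\in(o_S,c_S(T)]$ is
\[
\pi_{S,Q}(z)=s_{Q(t_S(z))}+\sum_{\substack{(t,j)\in\RR_Q\\ t>t_S(z)}}g_j\bigl(n_S(z,t)\bigr).
\]
All these functions of $z$ are step functions, so the integrals below are finite sums.

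\begin{lemma}\label{lem:main}
For every branch $S$ and every cap $Q$ for $S$,
\[
\down(S)\le\int_{o_S}^{c_S(T)}\omega_S(z)\,\pi_{S,Q}(z)\,dz.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{th:upper}]
In a game of width $k$, at most $k-1$ forks are present at once. Hence the constant $k$ is a cap for $S_0$. It has no raises, so all prices equal $s_k$. Moreover $\omega_{S_0}\le s_k$ and $c_{S_0}(T)=\OPT$. Lemma~\ref{lem:main} and~\eqref{eq:updown} give $\cost(\ALG)\le(2s_k^2-1)\OPT=D_k\OPT$. Now apply Lemma~\ref{lem:reduction}.
\end{proof}

\subsection{Analysis}

We prove Lemma~\ref{lem:main} by induction on the number of forks of $S$. The movements that follow a growing leaf along the stem of $S$ cover disjoint intervals of depths, all at most $c_S(T)$. Since $\omega_S\pi_{S,Q}\ge1$, they are paid for by the part of the integral that lies along the stem. This settles the case that $S$ has no fork.

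From now on, let $v$ be the top fork of $S$ and $d$ its depth. Let $B$ be the side of $v$ that dies first, let $\delta$ be the time of the deletion that kills it, and let $A$ be the other side. Write $\down(v)$ for the downward movement during switches at $v$. It remains to prove
\begin{equation}\label{eq:goal}
\down(v)+\down(A)+\down(B)\le\int_{(d,\,c_S(T)]}\omega_S(z)\,\pi_{S,Q}(z)\,dz.
\end{equation}
We abbreviate $\RR=\RR_Q$ and
\[
\bar c=c_S(\delta-1),\qquad \bar c_A=c_A(\delta-1),\qquad \bar c_B=c_B(\delta-1)=c_B(T),\qquad \bar Q=Q(\delta-1).
\]
From time $\delta$ on, $A$ and $S$ have the same leaves. The definition of the clocks therefore gives
\begin{equation}\label{eq:after}
c_A(t)=\max\{\bar c_A,c_S(t)\}\qquad\text{for }t\ge\delta.
\end{equation}
While $v$ is present, let $\sigma(t)=s_{p_S(t)-1}$. This is nondecreasing in $t$, and the switching factor at $v$ is $1+1/\sigma(t)$. During this period both sides have smaller rank than $S$. Hence
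\begin{equation}\label{eq:weights}
\omega_X(z)\le\sigma(t_X(z))\qquad\text{for }X\in\{A,B\}\text{ and }z\in(d,\bar c_X].
\end{equation}

\subsubsection{Leads and switches}

The next two claims contain all that we need from the switching rule.

\begin{claim}\label{cl:lead}
Let $v$ be present at time $t$. If $c_S(t)\le d$, then $c_A(t)=c_B(t)=d$. Otherwise,
\[
\int_{c_S(t)}^{c_A(t)}\omega_A(z)\,dz+\int_{c_S(t)}^{c_B(t)}\omega_B(z)\,dz\le c_S(t)-d.
\]
\end{claim}
\begin{proof}
We first note that $\min\{c_A,c_B\}=\max\{c_S,d\}$ while $v$ is present. When $v$ is created, both sides of this equation are $d$. When $\ALG$ is in $S$, it follows from~\eqref{eq:clock} and $c_S=\min\{m_A,m_B\}\ge d$. When $\ALG$ is not in $S$, the update of the clocks preserves it.

Thus at most one $X\in\{A,B\}$ has $c_X(t)>\max\{c_S(t),d\}$. If there is none, we are done. Otherwise let $t'\le t$ be the time at which the clock of $X$ reached the value $c_X(t)$. It rose above $c_S(t')$, so $\ALG$ was in $X$. Therefore $c_X(t)=m_X(t')$, and $c_S(t')=m_S(t')$ is the least depth on the other side of $v$. The ratio invariant at time $t'$ says that
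\[
\sigma(t')\bigl(c_X(t)-c_S(t')\bigr)\le c_S(t')-d.
\]
In particular $d<c_S(t')\le c_S(t)$. By~\eqref{eq:weights}, we have $\omega_X\le\sigma(t')$ on $(d,c_X(t)]$, and the claim follows.
\end{proof}

\begin{claim}\label{cl:switch}
We have $\down(v)\le\int_{(d,\bar c]}\bigl(\sigma(t_S(z))+1\bigr)\,dz$.
\end{claim}
\begin{proof}
Let the switches at $v$ occur at times $t_1<\dots<t_\ell<\delta$. The $i$-th one descends by $r_i=m_S(t_i)-d=c_S(t_i)-d$. If it leaves the side $X$, then $m_X(t_i)-d>(1+1/\sigma(t_i))\,r_i$.

Let $i<\ell$. The next switch at $v$ either enters or leaves $X$, so $\ALG$ enters $X$ at some time in $(t_i,t_{i+1}]$. It does so by a switch at $v$ or at a higher fork, and thus arrives at a shallowest leaf of $S$. Hence $r_{i+1}\ge m_X(t_i)-d$, and
\[
r_i\le\sigma(t_i)(r_{i+1}-r_i)\le\int_{c_S(t_i)}^{c_S(t_{i+1})}\sigma(t_S(z))\,dz.
\]
We sum over $i<\ell$ and add $r_\ell\le\bar c-d$.
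\end{proof}

Suppose that $\bar c\le d$. Then $\bar c_A=\bar c_B=d$ and $\down(v)=0$ by the two claims. The function $Q$ is a cap for both sides, and the induction hypothesis gives $\down(B)=0$. By~\eqref{eq:after}, the clocks of $A$ and $S$ pass the same depths $z>d$ at the same times. So $\omega_A\le\omega_S$ and $\pi_{A,Q}\le\pi_{S,Q}$ at these depths, and the induction hypothesis for $A$ yields~\eqref{eq:goal}.

We assume from now on that $\bar c>d$. Then $v$ is open during a nonempty interval of times $J=\{\beta,\dots,\delta-1\}$, on which $Q\ge2$. By Claim~\ref{cl:lead}, we have $t_X(z)\in J$ for $X\in\{A,B\}$ and $z\in(d,\bar c_X]$. For $z\in(d,\bar c]$, we also have $t_S(z)\in J$ and $t_X(z)\le t_S(z)$.

\subsubsection{Caps for the two sides}

Let $\theta$ be the first time $t\ge\delta$ with $c_S(t)\ge\bar c_A$, or $\theta=\infty$ if there is none. This is when the clock of $S$ catches up with that of $A$. We say that $A$ is \emph{promoted} if $\theta<\infty$ and $Q(t)\ge\bar Q$ for all $t\in[\delta,\theta]$. This is the case in which $B$ will have to pay for a raise of the cap of $A$.

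For $t\in J$, let $N(t)$ be the number of forks of $A$ that are open at all times in $[t,\delta-1]$, and let
\[
G(t)=\begin{cases}g_{\bar Q-1}(N(t))&\text{if $A$ is promoted,}\\0&\text{otherwise.}\end{cases}
\]
Both $N$ and $G$ are nondecreasing. Put $\bar G=G(\delta-1)$. For $t\in J$ and $z\in(d,\bar c_A]$ define
\begin{align*}
U(t)&=\sum_{\substack{(t',j)\in\RR\\ t<t'<\delta}}\Delta_j,&
P_A(z,t)&=s_{Q(t)-1}+\sum_{\substack{(t',j)\in\RR\\ t<t'<\delta}}g_{j-1}\bigl(n_A(z,t')\bigr),\\
P_B(t)&=s_{Q(t)-1}+U(t)-G(t),&
\phi(t)&=s_{Q(t)-1}+\tfrac65U(t)-G(t).
\end{align*}
A raise $(t,j)$ with $\beta<t<\delta$ adds $\Delta_j$ to $s_{Q-1}$ and removes $\Delta_j$ from $U$. Hence $s_{Q(t)-1}+U(t)$ is nonincreasing on $J$, and so are $P_B$ and $\phi$.

\begin{claim}\label{cl:B}
We have $P_B>0$ on $J$, and $\down(B)\le\int_d^{\bar c_B}\omega_B(z)P_B(t_B(z))\,dz$.
\end{claim}
\begin{proof}
For $t\in J$, let $Q^*(t)=\max_{t\le t'<\delta}Q(t')$ and $Q_B(t)=Q^*(t)-1-N(t)$. Set $Q_B=Q$ before time $\beta$ and $Q_B=1$ from time $\delta$ on. At time $t\in J$, at least $1+N(t)$ open forks of $S$ lie outside $B$. So $Q_B$ is positive and is a cap for $B$. It is nonincreasing from time $\beta$ on, which gives $\pi_{B,Q_B}(z)=s_{Q_B(t_B(z))}$.

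For $t\in J$, by~\eqref{eq:saving},
\[
s_{Q_B(t)}\le s_{Q^*(t)-1}-g_{Q^*(t)-1}(N(t))\le s_{Q(t)-1}+U(t)-G(t)=P_B(t).
\]
The second step uses $Q^*(t)\ge\bar Q$, the monotonicity of $s_{Q-1}+U$, and $U\ge0$. The induction hypothesis for $B$ completes the proof.
\end{proof}

In particular $P_B(\delta-1)>0$, that is, $\bar G<s_{\bar Q-1}$. For $z\in(d,\bar c_A]$, set $\Lambda(z)=0$ if $\theta=\infty$, and otherwise
\[
\Lambda(z)=\sum_{j=\bar Q-1}^{Q(\theta)-1}g_j\bigl(n_A(z,\theta)\bigr)+\sum_{\substack{(t',j)\in\RR\\ t'>\theta}}g_j\bigl(n_A(z,t')\bigr).
\]
As usual, a sum over an empty range is zero.

\begin{claim}\label{cl:A}
We have
\[
\down(A)\le\int_d^{\bar c_A}\omega_A(z)\bigl(P_A(z,t_A(z))+\Lambda(z)\bigr)\,dz+\int_{(\bar c_A,\,c_S(T)]}\omega_S(z)\,\pi_{S,Q}(z)\,dz.
\]
\end{claim}
\begin{proof}
Define
\[
Q_A(t)=\begin{cases}
Q(t)-1&\text{if }t\in J,\\
\bar Q-1&\text{if }\delta\le t<\theta,\\
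Q(t)&\text{otherwise.}
\end{cases}
\]
We check that this is a cap for $A$. The first case is valid because $v$ is open, and the third is trivial. Let $\delta\le t<\theta$. Then $\ALG$ is not in $A$, as otherwise $c_S(t)=m_A(t)\ge\bar c_A$. By~\eqref{eq:after}, the clock of $A$ does not change at time $t$. Going down from $A$ and using~\eqref{eq:clock}, we see that no clock inside $A$ changes at time $t$, even for a newly created branch. A newly created fork is not open, again by~\eqref{eq:clock}. So no fork of $A$ becomes open, and the bound from time $\delta-1$ remains valid.

After time $\beta$, the raises of $Q_A$ are:
\begin{itemize}[nosep]
\item $(t,j-1)$ for each $(t,j)\in\RR$ with $\beta<t<\delta$;
\item $(\theta,j)$ for $\bar Q-1\le j<Q(\theta)$, if $\theta<\infty$;
\item each $(t,j)\in\RR$ with $t>\theta$.
\end{itemize}
Thus $\pi_{A,Q_A}(z)=P_A(z,t_A(z))+\Lambda(z)$ for $z\in(d,\bar c_A]$. By~\eqref{eq:after}, the clocks of $A$ and $S$ pass the same depths $z>\bar c_A$, and they do so at the same time $t_A(z)=t_S(z)\ge\theta$. At these depths $\omega_A\le\omega_S$ and $\pi_{A,Q_A}=\pi_{S,Q}$. Now apply the induction hypothesis to $A$.
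\end{proof}

\subsubsection{Paying for the leads}

Claims~\ref{cl:B} and~\ref{cl:A} evaluate $P_A$ and $P_B$ when the clock of a side passes a depth. We need their values at the time the clock of $S$ passes it, which may be later. The function $\phi$ pays for the difference.

\begin{claim}\label{cl:shift}
We have
\begin{multline*}
\int_d^{\bar c_A}\omega_A(z)P_A(z,t_A(z))\,dz+\int_d^{\bar c_B}\omega_B(z)P_B(t_B(z))\,dz\\
\le\int_d^{\bar c}\Bigl(\omega_A(z)P_A(z,t_S(z))+\omega_B(z)P_B(t_S(z))+\phi(t_S(z))\Bigr)\,dz+\int_{\bar c}^{\bar c_A}\omega_A(z)\,\bar G\,dz.
\end{multline*}
\end{claim}
\begin{proof}
Write $P_B(z,t)=P_B(t)$, and extend the functions to time $\delta$ by $P_A(z,\delta)=\bar G$ and $P_B(\delta)=\phi(\delta)=0$. For $t\in J$ let $\lambda(t)=\phi(t)-\phi(t+1)$. This is nonnegative, since $\phi$ is nonincreasing on $J$ and $\phi(\delta-1)=P_B(\delta-1)>0$. We claim that
\begin{equation}\label{eq:drop}
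P_X(z,t)-P_X(z,t+1)\le\lambda(t)\qquad\text{for }X\in\{A,B\}\text{ and }t\in J.
\end{equation}
For $t=\delta-1$, both sides equal $s_{\bar Q-1}-\bar G$. Let $t<\delta-1$. For $X=B$, the inequality holds because $\phi-P_B=U/5$ is nonincreasing. For $X=A$, it holds because $G$ is nondecreasing and because each raise $(t+1,j)\in\RR$ has $g_{j-1}(n_A(z,t+1))\le\frac65\Delta_j$ by~\eqref{eq:gmax}.

Let $\hat t(z)=t_S(z)$ if $z\le\bar c$, and $\hat t(z)=\delta$ otherwise. For $z\in(d,\bar c_X]$, the times $t$ with $t_X(z)\le t<\hat t(z)$ are exactly the $t\in J$ with $c_S(t)<z\le c_X(t)$. Summing~\eqref{eq:drop} over them gives
\[
P_X(z,t_X(z))\le P_X(z,\hat t(z))+\sum_{t\in J:\ c_S(t)<z\le c_X(t)}\lambda(t).
\]
Multiply by $\omega_X(z)$, integrate over $(d,\bar c_X]$, and add the results for $A$ and $B$. The terms $P_X(z,\hat t(z))$ produce everything on the right side of the claim except $\phi$. By Claim~\ref{cl:lead}, the remaining terms total
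\[
\sum_{t\in J}\lambda(t)\sum_{X\in\{A,B\}}\int_{c_S(t)}^{c_X(t)}\omega_X(z)\,dz\le\sum_{t\in J}\lambda(t)\bigl(c_S(t)-d\bigr)=\int_d^{\bar c}\phi(t_S(z))\,dz.\qedhere
\]
\end{proof}

\subsubsection{Comparing prices}

We first match the raises counted in $\Lambda$ with raises of $Q$, as far as possible.

\begin{claim}\label{cl:late}
Suppose $\theta<\infty$. Let $z\in(d,\bar c_A]$, and let $t_0\in[\delta-1,\theta]$ satisfy $t_0\ge t_S(z)$. Then
\[
\Lambda(z)\le\sum_{j=\bar Q-1}^{Q(t_0)-1}g_j\bigl(n_A(z,\theta)\bigr)+\sum_{\substack{(t',j)\in\RR\\ t'>t_0}}g_j\bigl(n_S(z,t')\bigr).
\]
\end{claim}
\begin{proof}
For each $j$ with $Q(t_0)\le j<Q(\theta)$ there is a raise $(t',j)\in\RR$ with $t_0<t'\le\theta$. By Claim~\ref{cl:open}, it satisfies $n_A(z,\theta)\le n_S(z,\theta)\le n_S(z,t')$. The terms of $\Lambda$ at time $\theta$ with $j<Q(t_0)$ appear in the first sum. Those after time $\theta$ are bounded using $n_A\le n_S$.
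\end{proof}

We now compare the two sides of~\eqref{eq:goal} depth by depth, starting with the depths that the clock of $S$ passes while $B$ is alive.

\begin{claim}\label{cl:range1}
For $z\in(d,\bar c]$ and $t=t_S(z)$,
\[
\omega_A(z)\bigl(P_A(z,t)+\Lambda(z)\bigr)+\omega_B(z)P_B(t)+\phi(t)+\sigma(t)+1\le\omega_S(z)\,\pi_{S,Q}(z).
\]
\end{claim}
\begin{proof}
We first show that
\begin{equation}\label{eq:Lambda}
\Lambda(z)\le G(t)+\sum_{\substack{(t',j)\in\RR\\ t'\ge\delta}}g_j\bigl(n_S(z,t')\bigr).
\end{equation}
This is trivial if $\theta=\infty$. If $\theta<\infty$ and $A$ is not promoted, we apply Claim~\ref{cl:late} with a time $t_0\in[\delta,\theta]$ at which $Q(t_0)<\bar Q$. Its first sum is then empty. If $A$ is promoted, we take $t_0=\delta-1$, and the first sum is $g_{\bar Q-1}(n_A(z,\theta))$. By Claim~\ref{cl:open}, the forks counted by $n_A(z,\theta)$ are open throughout $[t,\delta-1]$. So $n_A(z,\theta)\le N(t)$, and this sum is at most $G(t)$.

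Let $\sigma=\sigma(t)$. Then $\omega_S(z)=f(\sigma)$, and $\omega_A(z),\omega_B(z)\le\sigma$ by~\eqref{eq:weights}. Since $P_A$, $P_B$ and $\Lambda$ are nonnegative, the left side of the claim is at most
\begin{align*}
&\Bigl[(2\sigma+1)s_{Q(t)-1}+\sigma+1\Bigr]
+\sum_{\substack{(t',j)\in\RR\\ t<t'<\delta}}\Bigl[\sigma g_{j-1}\bigl(n_A(z,t')\bigr)+\left(\sigma+\tfrac65\right)\Delta_j\Bigr]\\
&\qquad+\Bigl[\sigma\Lambda(z)-(\sigma+1)G(t)\Bigr].
\end{align*}
By~\eqref{eq:CS}, the first bracket is at most $f(\sigma)s_{Q(t)}$. In the sum we have $j\ge2$, and $n_S(z,t')\ge n_A(z,t')+1$ because $v$ is present. So by~\eqref{eq:gstep}, each term is at most $f(\sigma)g_j(n_S(z,t'))$. The last bracket is at most $f(\sigma)$ times the sum in~\eqref{eq:Lambda}. These bounds add up to $f(\sigma)\pi_{S,Q}(z)$.
\end{proof}

It remains to treat the depths by which $A$ is ahead when $B$ dies.

\begin{claim}\label{cl:range2}
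Let $z\in(\bar c,\bar c_A]$. If $\theta=\infty$, then $\bar G+\Lambda(z)=0$. Otherwise $z\le c_S(T)$ and
\[
\omega_A(z)\bigl(\bar G+\Lambda(z)\bigr)\le\omega_S(z)\,\pi_{S,Q}(z).
\]
\end{claim}
\begin{proof}
The first statement holds by definition. Let $\theta<\infty$. Then $z\le c_S(\theta)$, and $t=t_S(z)$ lies in $[\delta,\theta]$. We have
\[
\bar G+\sum_{j=\bar Q-1}^{Q(t)-1}g_j\bigl(n_A(z,\theta)\bigr)\le\tfrac65s_{Q(t)}.
\]
Indeed, if $Q(t)<\bar Q$, then $A$ is not promoted and the left side is zero. Otherwise, by~\eqref{eq:gmax}, the left side is at most $s_{\bar Q-1}+\frac65(s_{Q(t)}-s_{\bar Q-1})$. Claim~\ref{cl:late} with $t_0=t$ now gives $\bar G+\Lambda(z)\le\frac65\pi_{S,Q}(z)$.

At time $t_A(z)<\delta\le t$, the rank of $S$ already exceeded that of $A$. Hence $\omega_S(z)\ge f(\omega_A(z))\ge\sqrt2\,\omega_A(z)\ge\frac65\omega_A(z)$, and the claim follows.
\end{proof}

Finally, add the bounds of Claims~\ref{cl:switch}, \ref{cl:B} and~\ref{cl:A}, and apply Claim~\ref{cl:shift}. This bounds $\down(v)+\down(A)+\down(B)$ by a sum of three integrals. On $(d,\bar c]$ the integrand is the left side of Claim~\ref{cl:range1}. On $(\bar c,\bar c_A]$ it is $\omega_A(\bar G+\Lambda)$. On $(\bar c_A,c_S(T)]$ it is $\omega_S\pi_{S,Q}$. Claims~\ref{cl:range1} and~\ref{cl:range2} therefore imply~\eqref{eq:goal}. This completes the proof of Lemma~\ref{lem:main}.\qed

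\appendix

\section{Lower bound against adaptive online adversaries}\label{app:LB}

We prove Theorem~\ref{th:lower}. The division into phases and super-phases follows~\cite{CT26}. The last step is a recurrence argument of the kind familiar from linear search.

Let $\TT$ be the infinite rooted tree in which every vertex has two children at distance $h$, for each rational $h>0$. Our metric space is its vertex set, and both players start at the root. The subtree below any vertex is a copy of $\TT$, even after scaling by a positive rational.

Our adversaries choose their requests and their own moves as deterministic functions of the earlier answers. We may therefore describe a randomized algorithm by the conditional distribution of its next answer, given the requests and answers so far. Call an adversary \emph{$(k,M)$-simple} if the following hold for all possible answers.
\begin{itemize}
\item It issues at most $M$ requests, each consisting of at most $k$ vertices of depth at most $M$.
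\item Each request has at most one vertex that is not in the previous request. Here the root alone counts as request number $0$.
\item The adversary only moves downward, and its last request is a single vertex, of some depth $\ell\ge1$.
\end{itemize}
Such an adversary pays $\ell$. An algorithm $\ALG$ pays $2\,\down(\ALG)-\ell$ against it, where $\down(\ALG)$ is its total downward movement.

\begin{lemma}\label{lem:LB}
For every $k\ge1$ and $\rho<s_k^2$ there is an integer $M$ such that, for every randomized algorithm $\ALG$, some $(k,M)$-simple adversary achieves $\E[\down(\ALG)]\ge\rho\,\E[\ell]$.
\end{lemma}

Since $2s_k^2-1=D_k$, the lemma implies Theorem~\ref{th:lower}. An additive constant does not help, because applying the lemma to a scaled copy of $\TT$ makes $\ell$ as large as we wish.

\paragraph{Base of induction.} For $k=1$, the adversary requests one vertex of depth $1$.

\paragraph{Induction step.} Let $k\ge2$. We may assume $2s_{k-1}^2\le\rho<s_k^2$. Choose $0<R<s_{k-1}^2$ with $\rho<R+(\sqrt R+1)^2$, and let $M'$ be given by the lemma for $k-1$ and $R$. We have $0\le\sqrt{\rho-R}-\sqrt R<1$. Squaring gives $0<\rho-1<2\sqrt{R(\rho-R)}$, so
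\[
\gamma:=\frac{(\rho-1)^2}{4R(\rho-R)}<1.
\]
Put $K=(\rho+2R+1)/R$ and $\tau_0=\lceil2R+2\rceil$. Choose an integer $n\ge\tau_0+2$ with $K\gamma^{n-\tau_0-2}<1$, and set
\[
\eta=\frac1{n(M')^2},\qquad L=\lceil8nK^n\rceil.
\]
None of these constants depends on $\ALG$.

We describe a process with a \emph{limit} $H\in\{2,4,\dots,2^L\}$. Let $u_0,u_1$ be the two children of the root at depth $1$. Branch $b\in\{0,1\}$ consists of $u_b$ and its descendants. It has a distinguished vertex, its \emph{tip}, which is initially $u_b$. The process first requests $\{\text{root},u_0\}$ and then $\{u_0,u_1\}$. It continues with super-phases $i=1,\dots,n$. In super-phase $i$, branch $i\bmod2$ is \emph{active} and the other is \emph{passive}.

If $\ALG$ is at the passive tip when a super-phase begins, that super-phase is empty. Otherwise we play \emph{phases}, up to and including the first one in which $\ALG$ visits the passive tip.

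A phase starts with $\ALG$ at the active tip. Regard the subtree below this tip as a copy of $\TT$ scaled by $\eta$, and define an algorithm $\ALG'$ on it as follows. It adds the passive tip to each request and answers as $\ALG$ would, conditioned on the history. Once $\ALG$ has chosen the passive tip, $\ALG'$ answers by some fixed deterministic rule instead. The induction hypothesis supplies a $(k-1,M')$-simple adversary for $\ALG'$, which we fix as a function of the history alone. We play it against $\ALG'$ to the end, passing each request to $\ALG$ with the passive tip added. Its last vertex becomes the new active tip.

The process is \emph{cut off} as soon as a phase ends with a tip of depth at least $H$. Each phase deepens a tip by at least $\eta$ and at most $\eta M'\le1$. In each phase, $\ALG'$ moves down by at most $M'\cdot\eta M'=1/n$.

Let $X_0=1$. For $1\le i\le n$, let $X_i$ be the depth of the tip of branch $i\bmod2$ at the end of super-phase $i$, or at the cut-off if that comes first. Let $\mu_i=\E[X_i]\ge1$, and let $q_H$ be the probability of a cut-off. These quantities depend on $H$.

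For $0\le\tau<n$, adversary $(H,\tau)$ runs the process until the end of super-phase $\tau+1$ or the cut-off. It then requests the tip of branch $\tau\bmod2$. It serves all requests along the path to this tip: during phases in that branch it follows the recursive adversary, and during the other phases it waits. Thus $\ell=X_\tau$. There are at most $2^{L+1}/\eta$ phases, so all these adversaries are $(k,M)$-simple for an $M$ that does not depend on $\ALG$.

\paragraph{Online cost analysis.}

\begin{claim}\label{cl:LBcost}
Against adversary $(H,\tau)$,
\[
\E[\down(\ALG)]\ge R(\mu_\tau+\mu_{\tau+1})-2R-1+\max\Bigl\{0,\ \sum_{i=0}^\tau\mu_i-2nHq_H\Bigr\}.
\]
\end{claim}
\begin{proof}
Given the history before a phase, the expected downward movement of $\ALG'$ in it is at least $R$ times the expected gain in depth of the tip. The number of phases is bounded, and the gains total $X_\tau+X_{\tau+1}-2$. So the algorithms $\ALG'$ together move down by at least $R(\mu_\tau+\mu_{\tau+1}-2)$ in expectation. Call a phase \emph{complete} if $\ALG$ stays in the active branch, in which case it agrees with $\ALG'$. At most $n$ phases are incomplete, and discarding them loses at most $1$.

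Suppose there is no cut-off. Let $\theta_i$ be the first moment of super-phase $i$, possibly its start, at which $\ALG$ is at the passive tip. Let $\theta_0$ be the start of the game. At time $\theta_{i-1}$, $\ALG$ is at the root or in branch $i\bmod2$. So between $\theta_{i-1}$ and $\theta_i$ it descends from the root to depth $X_{i-1}$ in the other branch. The complete phases in this period take place in branch $i\bmod2$, so this movement has not been counted. Super-phases $1,\dots,\tau+1$ therefore contribute a further $\sum_{i=0}^\tau X_i$. If there is a cut-off, we forgo this sum, which is at most $n(H+1)\le2nH$.
\end{proof}

Assume for a contradiction that $\E[\down(\ALG)]<\rho\mu_\tau$ against every adversary $(H,\tau)$.

\begin{claim}\label{cl:limit}
Some limit $H$ satisfies $2nHq_H\le1$.
\end{claim}
\begin{proof}
Consider the process with limit $2^L$. Claim~\ref{cl:LBcost} and our assumption give $R\mu_{\tau+1}\le\rho\mu_\tau+2R+1$, and hence $\mu_{\tau+1}\le K\mu_\tau$. Let $W=\max\{X_{n-1},X_n\}$ be the final depth of the deeper tip. Then $\E[W]\le2K^n$.

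The process with limit $H$ is an initial part of this one, and it is cut off exactly when $W\ge H$. The powers of two from $2$ up to $W$ sum to at most $2W$. Hence $\sum_H Hq_H\le2\,\E[W]\le4K^n$. So one of the $L$ limits has $Hq_H\le4K^n/L\le1/(2n)$.
\end{proof}

Fix such an $H$, and let $Z_\tau=\sum_{i=0}^\tau\mu_i-2R-2$. This sequence is increasing, and it is positive for $\tau\ge\tau_0$. By Claim~\ref{cl:LBcost}, we have $R(\mu_\tau+\mu_{\tau+1})+Z_\tau\le\rho\mu_\tau$. Substituting $\mu_i=Z_i-Z_{i-1}$ gives
\[
RZ_{\tau+1}+(\rho-R)Z_{\tau-1}\le(\rho-1)Z_\tau\qquad\text{for }\tau_0<\tau<n.
\]
In particular $Z_{\tau_0+2}/Z_{\tau_0+1}\le K$. By the inequality of arithmetic and geometric means, we also get $Z_{\tau+1}Z_{\tau-1}\le\gamma Z_\tau^2$. So the ratio of consecutive terms shrinks by a factor $\gamma$ or better at each step, and
\[
1\le\frac{Z_n}{Z_{n-1}}\le K\gamma^{n-\tau_0-2}<1.
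\]
This contradiction proves Lemma~\ref{lem:LB}.\qed

\section{\texorpdfstring{Lower bound for the $k$-taxi problem}{Lower bound for the k-taxi problem}}\label{app:taxi}

In the hard $k$-taxi problem, a request $(a,b)$ is served by bringing one of $k$ taxis to $a$, at a cost equal to the distance driven. That taxi is then moved to $b$ for free. Coester and Koutsoupias~\cite{CK19} reduced layered graph traversal to this problem for deterministic algorithms. We give a version of their reduction in which the adversary also serves online.

\begin{proof}[Proof of Corollary~\ref{cor:taxi}]
All taxis start at the root of $\TT$. We may assume that the algorithm is lazy: it moves only the serving taxi, and it uses a taxi already at $a$ if there is one. Indeed, a lazy algorithm can follow any other algorithm at no greater cost by maintaining a minimum matching between the two configurations.

Consider multisets $Y_0,Y_1,\dots$ of size $k$, where $Y_0$ consists of copies of the root and $Y_t=Y_{t-1}-a_t+b_t$ for some $a_t\in Y_{t-1}$. Let $a_0$ be the root. We translate step $t$ into the two taxi requests $(a_{t-1},b_t)$ and $(a_t,a_t)$. We claim that after step $t$ the taxis occupy $Y_t+a_t-y_t$ for some $y_t\in Y_t$, and that the step costs $\dist(y_{t-1},y_t)$.

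This description holds initially, with $y_0$ the root. In step $t$, the first request is free and leads to the configuration $Y_t+a_t-y_{t-1}$. If $y_{t-1}\in Y_t$, the second request is free as well, and $y_t=y_{t-1}$. Otherwise $y_{t-1}=a_t$, the taxis occupy $Y_t$, and one of them drives from some $y_t\in Y_t$ to $a_t$. This proves the claim. Conversely, any chaser moving from $y_{t-1}\in Y_{t-1}$ to $y_t\in Y_t$ can be imitated online at the same cost, by driving a taxi from $y_t$ to $y_{t-1}$ after the first request.

Now represent each request of a $(k,M)$-simple adversary by a multiset of size $k$ with that support. We pass from one request to the next by single replacements, chosen by a fixed rule. If there is a new vertex, it goes in first, replacing a duplicate or a vertex that is no longer requested. Then the remaining obsolete entries are replaced by requested vertices. If nothing needs replacing, we use one step with $a_t=b_t$. Each multiset produced contains the new request, so the adversary can make its move in the first of these steps.

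The points $y_t$ at the ends of these groups of steps define a randomized chasing algorithm, which we extend arbitrarily to other request sequences. By the triangle inequality, it pays no more than the taxi algorithm. Lemma~\ref{lem:LB} provides a simple adversary for it, and this adversary can serve the taxi requests online at cost $\ell$.
\end{proof}

\section{Reduction to the evolving tree game}\label{app:reduction}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
For set chasing, let $Y_0=\{y_0\}$ and $W_0(y_0)=0$. For $y\in Y_t$ let
\[
W_t(y)=\min_{y'\in Y_{t-1}}\bigl(W_{t-1}(y')+\dist(y',y)\bigr).
\]
Attach the pair $(t,y)$ to $(t-1,y')$ for a minimizer $y'$, by an edge of length $\dist(y',y)$. This builds a tree online in which $(t,y)$ has depth $W_t(y)$. The least depth in its last layer is the offline optimum.

We maintain an evolving tree whose leaves correspond to the newest layer. When $Y_t$ arrives, we first delete the leaves whose pairs get no child. We then fork the others until there is one leaf for each child, and grow each of these by the length of its edge. The number of leaves never exceeds $\max\{|Y_{t-1}|,|Y_t|\}$. After these operations, the chaser moves to the point whose leaf the game algorithm occupies. The walk of the game algorithm maps to a walk of the same length in the tree of pairs, so by the triangle inequality the chaser pays no more.

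For layered graph traversal, let $Y_t$ be the set of vertices of layer $t$ that are reachable in the graph revealed so far, and measure distances at step $t$ in that graph. Then $W_t(y)$ is the distance from the source to $y$ in the revealed graph. This follows by induction, splitting a shortest path just before its first visit to layer $t$. The rest of the argument is unchanged.
\end{proof}

\end{document}
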